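\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}

\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Kur}{Kur}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\db}{\bar{\partial}}

\begin{document}

\title[Kuranishi spaces and Poisson structures]
{Kuranishi spaces of manifolds \\ with semiample anticanonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

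\begin{abstract}
We determine the Kuranishi space of a compact K\"ahler manifold with semiample anticanonical bundle: it is a cone of holomorphic Poisson structures over a smooth base.
This gives necessary and sufficient conditions for unobstructedness and for the invariance of anti-plurigenera.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We work over $\C$. For a compact connected complex manifold $X$, we write $\Theta_X$ for the tangent sheaf and $\Kur(X)$ for the Kuranishi space, a possibly non-reduced analytic germ.

Two classes of manifolds are known to be unobstructed although $H^2(X,\Theta_X)$ need not vanish. One consists of the K\"ahler manifolds with torsion canonical bundle (\cite{Bo,Ti,To,Ran}), and the other of the weak Fano manifolds (\cite{Sano}). These are the two extreme cases of manifolds with semiample anticanonical bundle.

Between the extremes, obstructions do occur. The product of $\PP^1$ and a torus of dimension at least two is the classical example (\cite{KS}). Sano asked whether they disappear when $-K_X$ is nef and $H^1(X,\cO_X)=0$ (\cite[end of Section 2]{Sano}).

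In this paper, we find all the obstructions when $-K_X$ is semiample.

Let $f\colon X\to \overline{X}$ be the fibration defined by $-K_X$. We call a bivector field $\sigma\in H^0(X,\wedge^2\Theta_X)$ {\it adapted} if
\begin{itemize}
\item $\sigma(dg,dg')=0$ for all meromorphic functions $g,g'$ pulled back from $\overline{X}$, that is, a general fibre of $f$ is coisotropic, and
\item $\sigma$ pairs to zero with every holomorphic $2$-form on $X$.
\end{itemize}
The adapted bivector fields form a vector space $I(X)$. Recall that $\sigma$ is {\it Poisson} if $\{g,g'\}:=\sigma(dg,dg')$ satisfies the Jacobi identity on local holomorphic functions. Our main result is as follows.

\begin{thm}\label{main}
Let $X$ be a compact K\"ahler manifold such that $-K_X$ is semiample. Let $M\subset \Kur(X)$ be the largest closed subspace over which all sections of $-kK_X$ extend for all $k>0$. Then $M$ is smooth, and $\Kur(X)$ is isomorphic to the germ at $(0,0)$ of
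\[
P:=\{(t,\sigma)\mid t\in M,\ \sigma \text{ is an adapted Poisson structure on } X_t\}.
\]
In particular, $\Kur(X)$ is defined in $M\times I(X)$ by equations which are homogeneous of degree one or two in the second variable.
\end{thm}

The analytic structure of $P$ is given in Section \ref{secbiv}, and the isomorphism respects nilpotents. The linear equations say that $\sigma$ extends to an adapted bivector field on $X_t$. The quadratic equations are the Jacobi identity. Thus, in contrast with \cite{Va}, the possible singularities are restricted; for instance, $\Spec\C[x]/(x^3)$ does not occur.

\begin{cor}\label{cor}
Let $X$ be as in Theorem \ref{main}.
\begin{enumerate}
\item[(i)] Deformations of $X$ are unobstructed if and only if, for all $t\in M$ near $0$, we have $\dim I(X_t)=\dim I(X)$ and every element of $I(X_t)$ is Poisson. This holds if $H^0(X,\wedge^2\Theta_X)=0$, or if a general fibre of $f$ has no non-zero vector field.
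\item[(ii)] The numbers $h^0(-kK)$, $k>0$, are all constant on the small deformations of $X$ if and only if $X$ has no non-zero adapted Poisson structure.
\item[(iii)] Every small deformation of $X$ has semiample anticanonical bundle or carries a non-zero holomorphic Poisson structure.
\end{enumerate}
\end{cor}

We have $I(X)=0$ when $K_X$ is torsion and when $X$ is weak Fano, so Theorem \ref{main} contains the two results quoted at the beginning. In dimension three we can also treat nef anticanonical bundles.

\begin{thm}\label{three}
Let $X$ be a smooth projective threefold such that $-K_X$ is nef and $H^1(X,\cO_X)=0$. If $X$ has no non-zero holomorphic Poisson structure, then $-K_X$ is semiample and deformations of $X$ are unobstructed.
\end{thm}

The hypothesis on Poisson structures cannot be dropped, even for a rational threefold with base point free anticanonical system (Example \ref{egrat}).

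Earlier results in this direction concern pairs. Unobstructedness of a manifold together with a smooth pluri-anticanonical divisor was proved, in various forms, in \cite{KKP}, \cite{Ia} and \cite[Theorem 2.2]{Sano}. Sano deduces the unobstructedness of $X$ when a cohomology vanishing forces the divisor to follow every deformation. The smoothness of $M$ is a variant of his theorem, combined with the use of cyclic covers to extend sections (cf.\ \cite{Le}, and \cite{BDF} for Calabi--Yau varieties). On the other side, Goto \cite{Go} and Hitchin \cite{Hi} showed that a Poisson structure and a K\"ahler class produce a deformation of the complex structure; see also \cite{FiM,Gu}. The new point of Theorem \ref{main} is that this construction accounts for all deformations which the divisor does not follow, and for all obstructions.

Here is an outline of the proof. The construction of Goto and Hitchin gives a deformation of $X$ over $P$. On tangent and obstruction spaces it acts by cup product with powers of the K\"ahler class. We control these maps by the hard Lefschetz theorem on two cyclic covers, one of $X$ and one of a pluri-anticanonical divisor (Lemma \ref{lef}). This use of a flag of divisors is suggested by the description of the perverse filtration in \cite{dCM}. Finally we show that the obstructions of $P$ lie in the part of cohomology on which these cup products are injective (Proposition \ref{lift}).

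\section{Proof of the main theorem}

Let $X$ be as in Theorem \ref{main}, of dimension $n\ge2$ (curves are clear). Fix a K\"ahler form $\omega$. Set $L:=\cO_X(-K_X)$, choose $r>0$ such that $L^r$ is globally generated, and put $m:=7r$.

Let $Art$ be the category of Artinian local $\C$-algebras with residue field $\C$. On a deformation $X_A$ over $A\in Art$, the symbols $\Theta$, $\Omega^k$, $L$ and $d$ are relative to $A$. We use the canonical isomorphism
\[
\wedge^p\Theta\simeq \Omega^{n-p}\otimes L,\qquad \tau\mapsto u_\tau ,
\]
under which contraction with a $1$-form becomes, up to sign, the wedge product with it. For a bivector $\sigma$ and a $1$-form $\alpha$, we set $\sigma^\sharp\alpha:=\sigma(\alpha,\cdot)$. The trivector $\Jac(\sigma)$ is defined by
\[
\Jac(\sigma)(dg_1,dg_2,dg_3)=\{g_1,\{g_2,g_3\}\}+\{g_2,\{g_3,g_1\}\}+\{g_3,\{g_1,g_2\}\}.
\]

\subsection{Deformations which preserve the fibration}

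For a smooth divisor $\Delta$ in a manifold $W$, set
\[
\Omega^k_{W,\Delta}:=\ker(\Omega^k_W\to\Omega^k_\Delta)=\Omega^k_W(\log\Delta)(-\Delta).
\]
For $D\subset X$, the sheaf $\Omega^{n-p}_{X,D}\otimes L$ corresponds to $\wedge^p\Theta(-\log D)$. In the next lemma $L$, $m$ and $r$ are arbitrary, $W$ may be disconnected and $\Delta$ may be empty.

\begin{lem}\label{cover}
Let $(W,\omega)$ be a compact K\"ahler manifold of pure dimension $N$, $L$ a line bundle and $s\in H^0(W,L^m)$ a section with smooth zero divisor $\Delta$. Consider a deformation of $(W,L,s)$ over $A\in Art$, and let $\pi\colon Z_A\to W_A$ be the cyclic cover $y^m=s$. Let $0<j<m$. Then $u\mapsto y^{-j}\pi^*u$ identifies $\Omega^k_{W_A,\Delta_A}\otimes L^j$ with an eigensheaf of $\pi_*\Omega^k_{Z_A}$, and the following hold.
\begin{enumerate}
\item[(i)] The modules $H^q(\Omega^k_{W_A,\Delta_A}\otimes L^j)$ are free and commute with base change, and the differential of $Z_A$ induces zero on them.
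\item[(ii)] For $k+q\le N$, the cup product with $\omega^{N-k-q}$ is an isomorphism
\[
H^q(\Omega^k_{W,\Delta}\otimes L^j)\to H^{N-k}(\Omega^{N-q}_{W,\Delta}\otimes L^j).
\]
\item[(iii)] Let $u\in H^0(\Omega^k_{W_A,\Delta_A}\otimes L^j)$ and $a,b\in H^0(W_A,L^r)$, where $0<r<m-j$. Then $d(a/y^r)\wedge y^{-j}\pi^*u=0$ and $(a\,db-b\,da)\wedge u=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Near $\Delta$, take relative coordinates with $s=z_1$. The eigensheaf with the character of $y^{-j}$ is generated by $y^{m-j}dz_H$ and $y^{m-j-1}dy\wedge dz_H$, where $1\notin H$. Up to constants, these are $y^{-j}z_1dz_H$ and $y^{-j}dz_1\wedge dz_H$. This gives the identification.

The space $Z_A$ is smooth over $A$. The class $\pi^*[\omega]$ on its central fibre is K\"ahler, since $\pi$ is finite. So (ii) is an eigenpart of the hard Lefschetz theorem. Likewise (i) is an eigenpart of Deligne's theorem that $H^q(\Omega^k_{Z_A})$ is free and commutes with base change and that the Hodge spectral sequence degenerates (\cite[Th\'eor\`eme 5.5]{De}; the proof over an Artinian base only uses degeneration on the central fibre).

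By (i), both $y^{-j}\pi^*u$ and $y^{-j-r}\pi^*(au)$ are closed. This gives the first equality of (iii). The second follows from the first for $a$ and for $b$.
\end{proof}

We recall how sections vary in the Kuranishi family (cf.\ \cite{Do}). The family is given by Beltrami differentials $\varphi(t)$ on $X$ which depend holomorphically on $t$. Let $\mathcal{E}$ be one of $L^k$, $\Omega^k$, $\wedge^k\Theta$. The corresponding bundle on $X_t$ is the same $C^\infty$ bundle with an operator $\db+N_t$, where $N_t$ has order at most one, is holomorphic in $t$, and $N_0=0$. Let $\mathbf{H}$ and $G$ be the harmonic projection and the Green operator on $X$. A holomorphic section $u$ on $X_t$ with $\mathbf{H}u=x\in H^0(X,\mathcal{E})$ is equal to
\begin{equation}\label{sections}
u(t,x):=(1+\db^*GN_t)^{-1}x.
\end{equation}
So the sections are parametrised, also over Artinian bases, by the solutions of $(\db+N_t)u(t,x)=0$. These equations, taken at all points of $X$, are linear in $x$ with coefficients holomorphic in $t$. The ideal of the coefficients defines the largest subspace over which all sections of $\mathcal{E}$ extend. In particular $M$ exists.

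\begin{prop}\label{M}
\begin{enumerate}
\item[(i)] If some $s\in H^0(X,L^m)$ with smooth zero divisor $D$ lifts to a deformation $X_A$, then all sections of $L^k$ lift to $X_A$ for all $k>0$.
\item[(ii)] $M$ is smooth. For $D$ as in (i), its tangent space $T_0M$ is the image of $H^1(\Theta(-\log D))\to H^1(\Theta)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) We have $\Omega^n_{X,D}\otimes L^{r+1}=L^r$, so all sections of $L^r$ lift by Lemma \ref{cover}(i). Given $k$, take $l$ with $lr>k+1$. A general homogeneous polynomial of degree $l$ in the sections of $L^r$ has a smooth zero divisor and lifts. Lemma \ref{cover}(i) for this section, with $j=k+1$, gives the claim.

(ii) Let $\Def_{(X,s)}$ be the deformation functor of the pair $(X,s)$. Given $(X_A,s_A)$, the usual \v{C}ech argument shows that its extensions to $A[\epsilon]/(\epsilon^2)$ are classified by $\mathbb{H}^1$ of the complex
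\[
\Theta\to L^m,\qquad v\mapsto \Lie_v s_A,
\]
placed in degrees $0$ and $1$. The inclusion of the subcomplex $\Theta(-\log D_A)\to s_A\cO$ is a quasi-isomorphism, since the quotient is the isomorphism $\mathcal{N}_{D_A/X_A}\to L^m|_{D_A}$. On the cyclic cover, $\Psi:=y^{-1}$ is a holomorphic $n$-form and $s_A=\Psi^{-m}$. Hence $d(\iota_v\Psi)=-\frac1m(\Lie_vs_A/s_A)\Psi$, and the subcomplex is isomorphic to an eigenpart of $d\colon \pi_*\Omega^{n-1}_{Z_A}\to\pi_*\Omega^n_{Z_A}$. Lemma \ref{cover}(i) gives an exact sequence
\[
0\to H^0(\cO_{X_A})\to\mathbb{H}^1\to H^1(\Theta(-\log D_A))\to0
\]
and shows that a surjection of Artinian rings induces a surjection on $\mathbb{H}^1$. Thus $\Def_{(X,s)}$ has the $T^1$-lifting property, and it is smooth by \cite[Theorem A]{FM}.

Now take a surjection $A'\to A$ and a point of $M(A)$. We lift $s$ to $X_A$, and then lift $(X_A,s_A)$ to $A'$. By versality the resulting deformation comes from a lift of the given point to $\Kur(X)(A')$, and this lift lies in $M(A')$ by (i). So $M$ is smooth. The description of $T_0M$ follows from (i) and the exact sequence for $A=\C$.
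\end{proof}

\subsection{Adapted bivector fields}\label{secbiv}

Extend a basis of $H^0(X,L^r)$ to the family over $M$. Let $s_1,s_2$ be two general homogeneous polynomials of degree $7$ in these sections, and set
\[
D:=\{s_1=0\},\qquad Y:=\{s_1=s_2=0\}.
\]
These are empty or smooth of codimension one and two, respectively. Every point of $M(A)$ gives $X_A\supset D_A\supset Y_A$, and Lemma \ref{cover} applies both to $(X_A,s_1)$ and to $(D_A,s_2)$.

The letters $\lambda,\lambda'$ will denote twisted $1$-forms $a\,db-b\,da$ with $a,b\in H^0(X_A,L^r)$. We call $\tau\in H^0(X_A,\wedge^p\Theta)$ {\it involutive} if $\lambda\wedge\lambda'\wedge u_\tau=0$ for all $\lambda,\lambda'$. A bivector field on $X_A$ is {\it adapted} if it is involutive and annihilates $H^0(X_A,\Omega^2)$. For $A=\C$ this agrees with the definition in the introduction.

All sections of $L^r$ and of $\Omega^2$ extend over $M$. So, with $\sigma(t,x)$ as in \eqref{sections}, we can define $P\subset M\times H^0(X,\wedge^2\Theta)$ by the equations
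\[
(\db+N_t)\sigma=0,\quad \sigma(\lambda,\lambda')=0,\quad \sigma(\theta)=0\ \ (\theta\in H^0(\Omega^2)),\quad \Jac(\sigma)=0,
\]
taken at all points of $X$. The last is quadratic in $x$. The others are linear in $x$ and define $I(X)$ at $t=0$, so eliminating variables embeds $P$ in $M\times I(X)$ as stated in Theorem \ref{main}. An $A$-point of the germ $(P,(0,0))$ is a point of $M(A)$ together with an adapted Poisson structure on $X_A$ which vanishes modulo $\fm_A$.

\begin{lem}\label{invol}
Let $X_A$ be given by a point of $M(A)$.
\begin{enumerate}
\item[(i)] If $\tau$ is involutive, then the pull-back of $u_\tau$ to $Y_A$ is zero.
\item[(ii)] If $\sigma$ is a bivector field and the pull-back of $u_\sigma$ to $Y_A$ is zero, then $\sigma$ is involutive and $\sigma^\sharp\lambda\in H^0(\Theta(-\log D_A)\otimes L^{2r})$ for every $\lambda$.
\item[(iii)] Let $v_1,v_2\in H^0(\Theta(-\log D_A)\otimes L^{2r})$ and $a,b\in H^0(X_A,L^r)$. Then the vector fields $w_i:=v_i/a^2$ on $\{a\ne0\}$ commute and annihilate $b/a$.
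\end{enumerate}
\end{lem}

\begin{proof}
(i) Locally $Y_A$ is defined by $g_i=s_i/a^7$ for $i=1,2$. These are polynomials in ratios $b/a$, so $dg_1\wedge dg_2\wedge u_\tau=0$.

(ii) The pull-back of $u_\sigma$ to $D_A$ is a section of $\Omega^{n-2}_{D_A,Y_A}\otimes L$. By Lemma \ref{cover}(iii) on $D_A$, the form $\lambda\wedge u_\sigma$ pulls back to zero on $D_A$. So it is a section of
\[
\Omega^{n-1}_{X_A,D_A}\otimes L^{1+2r}\simeq\Theta(-\log D_A)\otimes L^{2r}.
\]
By Lemma \ref{cover}(iii) on $X_A$, we get $\lambda'\wedge\lambda\wedge u_\sigma=0$.

(iii) Lemma \ref{cover}(iii) gives $w_i(b/a)=0$. On the open set $\{ay\ne0\}$ of the cyclic cover of $X_A$, we have
\[
\iota_{w_i}\Psi=(y^r/a)^2\,y^{-1-2r}\pi^*u_{v_i},\qquad
\iota_{w_1\wedge w_2}\Psi=(y^r/a)^4\,y^{-1-4r}\pi^*u_{v_1\wedge v_2}.
\]
These forms are closed by Lemma \ref{cover}(i) and (iii), because $1+5r<m$. Cartan's formula then gives $\iota_{[w_1,w_2]}\Psi=\pm d\,\iota_{w_1\wedge w_2}\Psi=0$.
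\end{proof}

On the central fibre, we have the exact sequence
\begin{multline*}
H^q(\Omega^k_{X,D}\otimes L)\to H^q(\Omega^k_X\otimes L)\xrightarrow{\ \rho\ }H^q(\Omega^k_D\otimes L)\\
\xrightarrow{\ \delta\ }H^{q+1}(\Omega^k_{X,D}\otimes L)\to H^{q+1}(\Omega^k_X\otimes L).
\end{multline*}
Its maps commute up to sign with the cup product with $\omega$. Set
\[
V_p:=H^0(\Omega^{n-p}_{X,D}\otimes L)\subset H^0(\wedge^p\Theta),\qquad
Q_p:=H^0(\Omega^{n-p}_{D,Y}\otimes L)\subset H^0(\Omega_D^{n-p}\otimes L).
\]
Since $\Omega^{n-1}_{D,Y}=\Omega^{n-1}_D$, Lemma \ref{cover}(ii) on $D$ and on $X$ gives isomorphisms
\begin{align}
\omega^{p-1}&\colon Q_p\xrightarrow{\ \sim\ }H^{p-1}(\Omega^{n-1}_D\otimes L),\label{HLD}\\
\omega&\colon H^1(\Omega^{n-2}_{X,D}\otimes L)\xrightarrow{\ \sim\ }H^2(\Omega^{n-1}_{X,D}\otimes L).\label{HLX}
\end{align}

\begin{lem}\label{lef}
\begin{enumerate}
\item[(i)] The contraction $V_p\times H^0(X,\Omega^p)\to\C$ is a perfect pairing.
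\item[(ii)] The map $T_0M\oplus I(X)\to H^1(\Theta)$, $(\xi,\sigma)\mapsto\xi+\omega\cup\sigma$, is bijective.
\item[(iii)] Let $\beta\in H^1(\Omega^{n-2}_{X,D}\otimes L)$, and let $\gamma$ be an involutive trivector field which annihilates $H^0(X,\Omega^3)$. If $\omega\cup\beta+\omega^2\cup\gamma=0$ in $H^2(\Theta)$, then $\gamma=0$ and $\beta\in\delta(Q_2)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $Z$ be the cyclic cover of $X$ and $\chi$ the character of $\Psi$. By Lemma \ref{cover}, the $\chi$-part of $H^{n-p,0}(Z)$ consists of the forms $\iota_\tau\Psi$ with $\tau\in V_p$. The $\chi$-part of $H^{n,p}(Z)$ is isomorphic to $H^p(X,\cO_X)$, and consists of the classes of $\pi^*\bar\theta\wedge\Psi$ with $\theta\in H^0(X,\Omega^p)$. The pairing $\int_Z\alpha\wedge\overline{\alpha'}$ between these two parts is perfect, and
\[
\int_Z\iota_\tau\Psi\wedge\pi^*\theta\wedge\overline\Psi=\pm\,\tau(\theta)\int_Z\Psi\wedge\overline\Psi .
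\]

(ii) By Proposition \ref{M}, $T_0M$ is the kernel of $\rho$ on $H^1(\Theta)$. By Lemma \ref{invol}, a bivector field $\sigma$ is involutive if and only if $\rho(\sigma)\in Q_2$.

Suppose that $\sigma\in I(X)$ and $\omega\cup\sigma\in T_0M$. Then $\rho(\sigma)=0$ by \eqref{HLD}. So $\sigma\in V_2$, and $\sigma=0$ by (i). This proves injectivity.

Given $\xi\in H^1(\Theta)$, write $\rho(\xi)=\omega\cup v$ with $v\in Q_2$ by \eqref{HLD}. Then $\omega\cup\delta(v)=0$, so $\delta(v)=0$ by \eqref{HLX}. Hence $v=\rho(\sigma)$ for an involutive $\sigma$. By (i), we can add an element of $V_2$ to make $\sigma$ adapted. Then $\xi-\omega\cup\sigma\in\ker\rho=T_0M$.

(iii) Applying $\rho$ gives $\omega^2\cup\rho(\gamma)=0$. We have $\rho(\gamma)\in Q_3$ by Lemma \ref{invol}(i), so $\rho(\gamma)=0$ by \eqref{HLD}. Thus $\gamma\in V_3$, and $\gamma=0$ by (i). Now the class $\omega\cup\beta\in H^2(\Omega^{n-1}_{X,D}\otimes L)$ maps to zero in $H^2(\Theta)$. By \eqref{HLD}, it equals $\delta(\omega\cup v)$ for some $v\in Q_2$. Hence $\beta=\pm\delta(v)$ by \eqref{HLX}.
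\end{proof}

\subsection{Twisting by a Poisson structure}

We recall the construction of \cite{Hi}, in the language of gauge transformations of \cite{Gu}. We give the details because we need it over an Artinian base, together with a formula for its obstruction.

Let $T=T^{1,0}\oplus T^{0,1}$ be the complexified tangent bundle of $X$. In this subsection, all tensors are $C^\infty$ with coefficients in a ring $A\in Art$. An integrable Beltrami differential $\varphi$ with coefficients in $\fm_A$ defines a deformation $X_A$. Its graph $E_0\subset T$ over $T^{0,1}$ is closed under the Lie bracket, and $\cO_{X_A}$ consists of the functions annihilated by $E_0$. Using $T/E_0\simeq T^{1,0}$, we regard bivector fields on $X_A$ as sections of $\wedge^2T^{1,0}$.

Let $\sigma$ be a $C^\infty$ section of $\wedge^2T^{1,0}$ with coefficients in $\fm_A$, and let $B$ be a $2$-form. For $\xi\in E_0$ there is a unique $w=w(\xi)\in T$ such that
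\[
w-\sigma^\sharp(\iota_wB)=\xi .
\]
Set $E:=w(E_0)$ and $e(\xi,\xi'):=B(w(\xi),\xi')$. With $w'=w(\xi')$, we have
\[
e(\xi,\xi')=B(w,w')-\sigma(\iota_{w'}B,\iota_wB).
\]
So $e$ is skew, and we regard it as a $(0,2)$-form through $E_0\simeq T^{0,1}$.

We take $B=\omega+h+d\mu$, where $h$ is a harmonic $(0,2)$-form and $\mu$ is a $(0,1)$-form. Then $dB=0$ and $e=h+\db\mu+R$, where $R$ is a pointwise function of $(\varphi,\sigma,B)$ which vanishes for $\varphi=\sigma=0$. Hence the equations
\begin{equation}\label{fix}
h=-\mathbf{H}R,\qquad \mu=-\db^*GR
\end{equation}
have a unique solution, obtained by iteration. For this solution, $B\equiv\omega$ modulo $\fm_A$ and
\begin{equation}\label{coexact}
e=\db^*\db GR .
\end{equation}
We call the resulting subbundle $E$ the {\it twist} of $(\varphi,\sigma)$. It is the graph of a Beltrami differential, and it is functorial in $A$. To first order $w(\xi)=\xi+\sigma^\sharp(\iota_\xi\omega)$. So, for holomorphic $\sigma$, the Kodaira--Spencer class of the twist is $[\varphi]\pm\omega\cup\sigma$.

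\begin{lem}\label{twist}
\begin{enumerate}
\item[(i)] If $\sigma$ is holomorphic and Poisson on $X_A$, then $e=0$ and $E$ is integrable.
\item[(ii)] Let $A'\to A$ be a surjection with kernel $J$ such that $\fm_{A'}J=0$. Let $(\varphi,\sigma)$ be as above over $A'$, and assume that the reduction of $\sigma$ to $X_A$ is holomorphic and Poisson. Then the obstruction to lifting the twist from $A$ to $A'$ is the class of
\[
c_1\,\omega\cup\db\sigma+c_2\,\omega^2\cup\Jac(\sigma)
\]
in $H^2(\Theta)\otimes J$. Here $\db\sigma$ is computed on $X_{A'}$, and $c_1,c_2$ are non-zero universal constants.
\end{enumerate}
\end{lem}

\begin{proof}
We argue by induction on the length. Assume that we are in the situation of (ii) and that (i) holds over $A$, so that $e$ has coefficients in $J$. We prove (ii), and (i) over $A'$.

On $T\oplus T^*$ we use the pairing and the Dorfman bracket
\begin{align*}
\langle w+\alpha,w'+\alpha'\rangle&=\alpha(w')+\alpha'(w),\\
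[w+\alpha,w'+\alpha']&=[w,w']+\Lie_w\alpha'-\iota_{w'}d\alpha .
\end{align*}
Let $E_0^\perp\subset T^*$ be the annihilator of $E_0$. The subbundle
\[
\cG:=\{\xi+\sigma^\sharp\alpha+\alpha\mid\xi\in E_0,\ \alpha\in E_0^\perp\}
\]
is maximal isotropic, so $\cT(x_1,x_2,x_3):=\langle[x_1,x_2],x_3\rangle$ is an alternating tensor on $\cG$. Take local holomorphic coordinates $z_i$ on $X_{A'}$ and put $\zeta_i:=\sigma^\sharp dz_i+dz_i$. From the definitions,
\begin{gather*}
\cT(\xi,\xi',\cdot)=0,\qquad \cT(\xi,\zeta_i,\zeta_j)=\xi\{z_i,z_j\},\\
\cT(\zeta_i,\zeta_j,\zeta_k)=\Jac(\sigma)(dz_i,dz_j,dz_k).
\end{gather*}
Thus the components of $\cT$ are $\db\sigma$ and $\Jac(\sigma)$, which have coefficients in $J$.

Put $\widehat w:=w+\iota_wB$. The elements $\widehat w$ form an isotropic subbundle, and $[\widehat w,\widehat{w'}]=\widehat{[w,w']}$ since $dB=0$. For local sections $\xi_i$ of $E_0$, let $w_i:=w(\xi_i)$, and let $\varepsilon_i$ be the $(0,1)$-form $e(\xi_i,\cdot)$. Then $\iota_{w_i}B-\varepsilon_i\in E_0^\perp$ and $\sigma^\sharp\varepsilon_i=0$. Therefore
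\[
\widehat w_i=\ell_i+\varepsilon_i,\qquad \ell_i\in\cG,\qquad \ell_i\equiv\xi_i+\iota_{\xi_i}\omega \pmod{\fm_{A'}}.
\]

The map $w\mapsto w-\sigma^\sharp(\iota_wB)$ identifies $T/E$ with $T/E_0$. For $\alpha\in E_0^\perp$, we have $\alpha(w-\sigma^\sharp(\iota_wB))=\langle\widehat w,\sigma^\sharp\alpha+\alpha\rangle$. So the integrability tensor $[w_1,w_2]\bmod E$, evaluated on $\alpha$, equals
\[
\langle[\ell_1+\varepsilon_1,\ell_2+\varepsilon_2],\sigma^\sharp\alpha+\alpha\rangle .
\]
The brackets involving $\varepsilon_i$ are $1$-forms with coefficients in $J$, so they pair to zero with $\sigma^\sharp\alpha+\alpha$. What remains is $\cT(\ell_1,\ell_2,\sigma^\sharp\alpha+\alpha)$, whose arguments can be reduced modulo $\fm_{A'}$. We obtain
\[
(\db_{\xi_1}\sigma)(\iota_{\xi_2}\omega,\alpha)-(\db_{\xi_2}\sigma)(\iota_{\xi_1}\omega,\alpha)+\Jac(\sigma)(\iota_{\xi_1}\omega,\iota_{\xi_2}\omega,\alpha).
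\]
The integrability tensor of any lift represents the obstruction class, so this proves (ii). It also shows that $E$ is integrable if $\cT=0$.

Finally, expanding $\langle[\widehat w_1,\widehat w_2],\widehat w_3\rangle=0$ gives
\begin{align*}
0&=\cT(\ell_1,\ell_2,\ell_3)+(\Lie_{\xi_1}\varepsilon_2)(\xi_3)-d\varepsilon_1(\xi_2,\xi_3)+\varepsilon_3([\xi_1,\xi_2])\\
&=\cT(\ell_1,\ell_2,\ell_3)+\db e(\xi_1,\xi_2,\xi_3).
\end{align*}
If $\cT=0$, then $\db e=0$, and hence $e=0$ by \eqref{coexact}.
\end{proof}

\subsection{Comparison of obstructions}

By Lemma \ref{twist}(i), twisting defines a morphism $\Phi\colon P\to\Def_X$ of functors on $Art$. The following is the main step.

\begin{prop}\label{lift}
Let $A'\to A$ be a surjection in $Art$ whose kernel $J$ has length one, and let $(X_A,\sigma_A)\in P(A)$. If $\Phi(X_A,\sigma_A)$ lifts to $A'$, then so does $(X_A,\sigma_A)$.
\end{prop}

\begin{proof}
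We identify $J$ with $\C$. Since $M$ is smooth, the given point of $M(A)$ lifts to $M(A')$. Let $X'\supset D'\supset Y'$ be the corresponding deformation. By Lemma \ref{invol}(i), the pull-back of $u_{\sigma_A}$ to $D_A$ is a section of $\Omega^{n-2}_{D_A,Y_A}\otimes L$. By Lemma \ref{cover}(i), it lifts to
\[
v'\in H^0(\Omega^{n-2}_{D',Y'}\otimes L).
\]

On the members of a fine open cover of $X'$, choose holomorphic lifts $\sigma_\nu$ of $\sigma_A$ such that $u_{\sigma_\nu}$ pulls back to $v'$ on $D'$. This is possible because $\Omega^{n-2}_X\to\Omega^{n-2}_D$ is surjective. Their differences define a class
\[
\beta\in H^1(\Omega^{n-2}_{X,D}\otimes L).
\]
Every local lift of $\sigma_A$, holomorphic or not, has coefficients in $\fm_{A'}$, and two lifts differ by a term with coefficients in $J$. Since $\Jac$ is quadratic, it takes the same value on all of them. We obtain a global trivector field
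\[
\gamma:=\Jac(\sigma_\nu)\in H^0(X,\wedge^3\Theta).
\]
Glue the $\sigma_\nu$ by a partition of unity and apply Lemma \ref{twist}(ii). By our assumption, we get
\begin{equation}\label{ob}
\pm c_1\,\omega\cup\beta+c_2\,\omega^2\cup\gamma=0\quad\text{in } H^2(\Theta).
\end{equation}

\begin{claim}\label{cl1}
The trivector field $\gamma$ is involutive.
\end{claim}

\begin{proof}
It suffices to check this near a general point of $X$. Let $\kappa:=\dim\overline X$. Choose $a_0,\dots,a_\kappa\in H^0(X',L^r)$ such that, near this point, $a_0\neq0$ and the functions $g_i:=a_i/a_0$ restrict to local coordinates of $\overline X$. We must show that $\gamma(dg_i,dg_j,\cdot)=0$.

By Lemma \ref{invol}, $\sigma_A^\sharp(a_0\,da_i-a_i\,da_0)$ is a section of $\Theta(-\log D_A)\otimes L^{2r}$. By Lemma \ref{cover}(i), it lifts to $v_i\in H^0(\Theta(-\log D')\otimes L^{2r})$. The vector field $w_i:=v_i/a_0^2$ lifts $\sigma_A^\sharp dg_i$, and Lemma \ref{invol}(iii) on $X'$ gives
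\[
w_i(g_j)=0,\qquad [w_i,w_j]=0 .
\]
Complete the $g_i$ to local coordinates $(g_i,z_l)$ on $X'$. Define a local lift of $\sigma_A$ by $\{g_i,g_j\}:=0$ and $\{g_i,z_l\}:=w_i(z_l)$, lifting the brackets $\{z_k,z_l\}$ arbitrarily. Then $\{g_i,\cdot\}=w_i$. We may compute $\gamma$ from this lift, and so $\gamma(dg_i,dg_j,\cdot)=[w_i,w_j]=0$.
\end{proof}

\begin{claim}\label{cl2}
The trivector field $\gamma$ annihilates $H^0(X,\Omega^3)$.
\end{claim}

\begin{proof}
By Deligne's theorem, global holomorphic forms on $X$ or $X_A$ lift to $X'$, and those on $X'$ are closed. Let $\theta\in H^0(X',\Omega^3)$. Contraction with $\Jac(\sigma_\nu)$ is a constant multiple of the operator $[[\iota_{\sigma_\nu},d],\iota_{\sigma_\nu}]$. Since $d\theta=0$ and $\iota_{\sigma_\nu}\iota_{\sigma_\nu}\theta=0$, the function $\gamma(\theta)$ is a constant multiple of $\iota_{\sigma_\nu}d\,\iota_{\sigma_\nu}\theta$. Modulo $J$, the form $\iota_{\sigma_\nu}\theta$ is a global $1$-form on $X_A$, hence closed. So $d\,\iota_{\sigma_\nu}\theta$ has coefficients in $J$, and $\iota_{\sigma_\nu}$ kills it.
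\end{proof}

By \eqref{ob}, the two claims and Lemma \ref{lef}(iii), we have $\gamma=0$ and $\beta\in\delta(Q_2)$. We are free to change $v'$ by an element of $Q_2\otimes J$, and this changes $\beta$ by its image under $\delta$. So we can assume that $\beta=0$. After modifying the $\sigma_\nu$ by a cochain of $\Omega^{n-2}_{X,D}\otimes L\otimes J$, they glue to a holomorphic lift $\sigma'$ of $\sigma_A$ whose pull-back to $D'$ is $v'$. It is involutive by Lemma \ref{invol}(ii).

The map $\theta\mapsto\sigma'(\theta)$ on $H^0(X',\Omega^2)$ takes values in $J$, so it factors through $H^0(X,\Omega^2)$. By Lemma \ref{lef}(i), we can make it zero by adding an element of $V_2\otimes J$ to $\sigma'$. Then $\sigma'$ is adapted, and $\Jac(\sigma')=\gamma=0$. Hence $(X',\sigma')\in P(A')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The smoothness of $M$ is Proposition \ref{M}. By Lemma \ref{lef}(ii), $\Phi$ is bijective on tangent spaces. Along a small extension, the tangent space of $\Def_X$ acts transitively on the lifts of a given deformation. So Proposition \ref{lift} implies that $\Phi$ is smooth, and $\Phi$ is a hull of $\Def_X$.

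It remains to see that the twist converges. Insert $\varphi(t)$ and $\sigma(t,x)$ into \eqref{fix}. By the implicit function theorem in a H\"older space, there is a solution which depends holomorphically on $(t,x)\in M\times H^0(\wedge^2\Theta)$ near the origin. It is $C^\infty$, since $\mu$ satisfies $(\db\db^*+\db^*\db)\mu+\db^*R=0$, which is elliptic for small $(t,x)$. We obtain a holomorphic family of Beltrami differentials. Its integrability tensor and the form $e$ vanish on every Artinian subspace of $P$ at the origin by Lemma \ref{twist}(i), and hence on the germ $P$. This defines a deformation of $X$ over $P$, and so a classifying map $P\to\Kur(X)$ (\cite{Do}). The completion of this map is a morphism of hulls, hence an isomorphism. Therefore the map is an isomorphism of analytic germs.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The twist of $(X_t,0)$ is $X_t$. So the isomorphism $P\to\Kur(X)$ maps $M\times\{0\}$ into $M$, and hence onto $M$.

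(i) The germs $P$ and $M\times I(X)$ have the same tangent space. So $P$ is smooth if and only if $P=M\times I(X)$, which is the stated condition. It holds when $I(X)=0$. Suppose that a general fibre of $f$ has no vector field, and let $\sigma\in I(X)$. Each $\sigma^\sharp\lambda$ is tangent to the fibres of $f$, hence zero. So $dg\wedge u_\sigma=0$ for the local equations $g=s_1/a^7$ of $D$. Thus $\sigma\in V_2$, and $\sigma=0$ by Lemma \ref{lef}(i). (If $K_X$ is torsion, then $D=\emptyset$, and Lemma \ref{lef}(i) again gives $I(X)=0$.)

(ii) For $t\in M$ near $0$, the manifold $X_t$ is K\"ahler and $L^r$ is globally generated on it. Proposition \ref{M}(i), applied to each $X_t$, shows that all $h^0(X_t,L^k)$ are constant on a fixed neighbourhood of $0$ in $M$. Conversely, $h^0(X_t,L^m)<h^0(X,L^m)$ for $t\notin M$ near $0$, by \eqref{sections} and Proposition \ref{M}(i). So the anti-plurigenera are constant if and only if $P=M\times\{0\}$ as sets. Since $P$ is closed and its fibres over $M$ are cones, this holds near $0$ if and only if the fibre over $0$ is a point.

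(iii) Consider the twist of $(t,\sigma)\in P$. If $\sigma=0$, its anticanonical bundle is semiample. In general,
\[
\cG':=\{w+\alpha-\iota_wB\mid w+\alpha\in\cG\}
\]
is maximal isotropic and closed under the bracket, and $\cG'\cap T=E$ because $e=0$. Such a subbundle comes from a holomorphic Poisson structure for the complex structure $E$, in the same way as $\cG$ comes from $\sigma$ (\cite[Section 3]{Gu}). This structure has the same rank as $\sigma$, since $\cG$ and $\cG'$ have the same projection to $T$.
\end{proof}

\begin{eg}
Let $X=W\times F$, where $W$ is a complex torus of dimension $g$ and $F$ is a weak Fano manifold. Then $I(X)=H^0(\Theta_W)\otimes H^0(\Theta_F)$, and a dimension count using Lemma \ref{lef}(ii) gives $M=\Kur(W)\times\Kur(F)$. By Theorem \ref{main}, $\Kur(X)$ is the product of $\Kur(W)$ with
\[
\{(t,v_1,\dots,v_g)\mid t\in\Kur(F),\ v_i\in H^0(\Theta_{F_t}),\ [v_i,v_j]=0\}.
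\]
For $F=\PP^1$, we recover the obstruction found in \cite{KS}.
\end{eg}

\begin{eg}\label{egrat}
The linear equations can be non-trivial for a rational threefold with base point free anticanonical system.

Let $S\to\PP^1$ be the elliptic surface given by a general pencil of plane cubics, with fibres $F_c\in|{-}K_S|$, where $F_0$ is smooth. For $c$ near $0$, let $X_c$ be the blow-up of $S\times\PP^1$ along $F_0\times\{0\}$ and $F_c\times\{\infty\}$. Let $x$ be the coordinate on the base of $S$, and $x'$ that on the second factor. The polynomials
\[
x,\quad x',\quad xx',\quad (x-c)x'^2
\]
are sections of $\cO(1,2)$ on $\PP^1\times\PP^1$, and they generate the ideal of the points $(0,0)$ and $(c,\infty)$. Hence they give sections which generate $-K_{X_c}$, and the anticanonical model is a surface. By Proposition \ref{M}(i), the family $\{X_c\}$ is induced from the locus $M$ of $X:=X_0$.

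A bivector field on $X_c$ descends to $S\times\PP^1$. Since $H^0(\Theta_S)=0$, it is a section of $-K_S$. Near $F_0\times\{0\}$, write it as $a\,\partial_z\wedge\partial_x$, where $z$ is a local coordinate along the fibres and $a$ is a function on $S$. The field $\partial_x$ acquires a simple pole along the exceptional divisor, so the bivector field lifts there if and only if $a$ vanishes on $F_0$. The same holds for $F_c$. Therefore
\[
h^0(X_0,\wedge^2\Theta)=1,\qquad h^0(X_c,\wedge^2\Theta)=0\quad(c\ne0).
\]
A generator $\sigma$ on $X_0$ is Poisson, and it is adapted since $\{x,x'\}=0$. So $P$ contains the line $\{0\}\times\C\sigma$, while $P$ coincides with $M$ near the points given by $c\neq0$. Hence $\Kur(X)$ is reducible.

We have $\Kur(X\times\PP^{n-3})\simeq\Kur(X)$. So the theorem for weak Fano manifolds already fails for rational $n$-folds with $-K$ globally generated of Iitaka dimension $n-1$, for every $n\ge3$.
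\end{eg}

Our method needs semiampleness. We do not know the answer to the following question in dimension at least four.

\begin{prob}
Let $X$ be a smooth projective variety such that $-K_X$ is nef and $H^1(X,\cO_X)=H^0(X,\wedge^2\Theta_X)=0$. Is $-K_X$ semiample?
\end{prob}

\section{The threefold case}

We use the following facts about a smooth projective threefold $X$ with $-K_X$ nef. Here $\nu$ and $\kappa$ denote the numerical dimension and the Iitaka dimension of $-K_X$.
\begin{enumerate}
\item[(a)] If $\kappa=\nu$, then $-K_X$ is semiample (\cite[Theorem 6.1]{Ka}).
\item[(b)] If $H^1(X,\cO_X)=0$ and $\nu>0$, then $X$ is rationally connected or has a finite \'etale cover which is the product of $\PP^1$ and a K3 surface (\cite[Theorem 3.1, Corollary 4.4]{BP}).
\item[(c)] If $X$ is rationally connected and $\nu=1$, then $-K_X$ is semiample (\cite[Corollary 2.4]{BP}).
\end{enumerate}

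\begin{proof}[Proof of Theorem \ref{three}]
If $\nu=0$, then $K_X$ is torsion, and if $\nu=3$, then $X$ is weak Fano. In both cases $-K_X$ is semiample and $I(X)=0$. If $X$ is covered by the product of $\PP^1$ and a K3 surface, then $-K_X$ is semiample and a general fibre of $f$ has no vector field, so Corollary \ref{cor}(i) applies. By (b), we can assume that $X$ is rationally connected and $\nu\in\{1,2\}$.

Suppose that $\nu=1$. By (c), $-K_X$ is semiample and numerically proportional to a general fibre $F$ of $f$. Since $-K_X\cdot c_2(X)=24$, we have $c_2(F)\ne0$. As $K_F$ is torsion, $F$ is a K3 surface or an Enriques surface, and Corollary \ref{cor}(i) applies.

Suppose that $\nu=2$. We have $\chi(-K_X)=3$ by Riemann--Roch, and $H^2(X,-K_X)=0$ by the Kawamata--Viehweg vanishing theorem for nef divisors of numerical dimension two. Hence $h^0(-K_X)\ge3$.

Assume that $\kappa=1$. Then $|{-}K_X|$ is composed with a pencil, which is rational since $H^1(X,\cO_X)=0$. Thus $-K_X\sim 2F+N$, where $h^0(F)\ge2$ and $N$ is effective. Take independent sections $a,b$ of $\cO_X(F)$ and an equation $c$ of $N$. Then
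\[
u:=c\,(a\,db-b\,da)\in H^0(\Omega^1\otimes L)\simeq H^0(\wedge^2\Theta)
\]
is non-zero and locally satisfies $u\wedge du=0$. In dimension three this is the Jacobi identity, which contradicts our assumption.

Hence $\kappa=2$, and $-K_X$ is semiample by (a). Let $\sigma\in I(X)$, and let $g_i=a_i/a_0$ $(i=1,2)$ be algebraically independent ratios of sections of $L^r$. By Lemma \ref{invol},
\[
\Jac(\sigma)(dg_1,dg_2,\cdot)=[\sigma^\sharp dg_1,\sigma^\sharp dg_2]=0 .
\]
Since $\dim X=3$, this means that $\sigma$ is Poisson, so $\sigma=0$. Thus $I(X)=0$, and $\Kur(X)$ is smooth by Theorem \ref{main}.
\end{proof}

\end{document}
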